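# Spectral analysis of the Schrödinger operators with circle map potentials

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the discrete Schrödinger operator with potential $\lambda\chi_{[0,\beta)}(\theta+n\alpha)$. For every irrational $\alpha$, every $\beta$ and every $\lambda\neq0$, its spectrum is purely singular continuous unless $2\theta-\beta\in\mathbb Z+\alpha\mathbb Z$. This countable set of phases cannot be removed: for every $\alpha$ there are uncountably many $\beta$ such that, at $\theta=\beta/2$, the spectrum is pure point for all $\lambda\ne0$. This disproves a conjecture of Damanik, Liu and Qu on pattern Sturmian potentials.

**AMS classification:** 47B36 (37B10, 81Q10)

**Key words:** Spectral theory, codings of rotations, renormalization, trace map, palindromes, localization.

&nbsp;

The potentials considered here take two values and record the visits of an irrational rotation to an arc. Delyon and Petritis [DP] showed in 1986 that for almost every frequency and almost every phase the operator has no eigenvalue. When the length of the arc equals the frequency (the Sturmian case), the same is now known for all frequencies and phases [DKL]. Our subject is whether this remains true for an arbitrary arc.

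We find that it remains true at every phase where the orbit is not symmetric with respect to the arc. It can fail completely at the symmetric phases, for every frequency and every coupling.

The method comes from Sabot's analysis of a self-similar Sturm–Liouville operator [Sa]. There a renormalization equation is written for the propagator itself. The renormalized propagators stay bounded on the essential spectrum, and this allows one to compare a solution on neighbouring cells. The spectrum is then continuous, except for some atypical blow-ups, where the operator lives on a half-line and the eigenvalues in the gaps can exhaust the spectral measure.

Here the cells are given by the continued fraction of $\alpha$, and the symmetric phases take the place of the atypical blow-ups. We add two ingredients. The first is a way of carrying gap eigenvalues from one arc to the next. The second is a factorization of the propagators of two consecutive levels into four reflections.

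## 1. Definitions and results

Let $\mathbb T=\mathbb R/\mathbb Z$, and let $\|x\|$ be the distance from $x$ to $\mathbb Z$. We fix an irrational $\alpha\in(0,1)$, with partial quotients $a_k$ and convergents $p_k/q_k$. For $\beta\in(0,1)$, $\theta\in\mathbb T$ and a real $\lambda\neq0$, we consider on $\ell^2(\mathbb Z)$ the operator
$$H\psi(n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n),\qquad V(n)=\lambda\chi_{[0,\beta)}(\theta+n\alpha).\tag{1.1}$$
We say that the phase $\theta$ is *symmetric* if $2\theta-\beta\in\mathbb Z+\alpha\mathbb Z$. For given $\alpha$ and $\beta$, the symmetric phases form at most four orbits of the rotation.

We recall the following results.

**Proposition 1.1** ([R], Theorem 1.1). *A half-line Schrödinger operator whose potential takes finitely many values, and is not eventually periodic, has no absolutely continuous spectrum.*

In particular $H$ has none, so only the eigenvalues are in question.

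**Proposition 1.2.** *The operator $H$ has no eigenvalue in the following cases.*

*i) ([DP], [Ka]) For every $\beta$ and almost every $\theta$, if $a_k\ge4$ infinitely often.*

*ii) ([HKS]) For every $\alpha$ and $\beta$, and for $\theta$ in a dense $G_\delta$ set.*

*iii) ([DKL], [DL]) For every $\alpha$ and $\theta$, if $\beta\in\mathbb Z+\alpha\mathbb Z$.*

The periodic structure of these potentials and its spectral consequences are also the subject of the recent preprint [HP]. We have not been able to compare its statements with ours.

Our main result is the following.

**Theorem 1.1.** *Let $\alpha$ be any irrational number in $(0,1)$.*

*i) If $\theta$ is not symmetric, then the spectrum of $H$ is purely singular continuous, for every $\beta$ and every $\lambda\ne0$.*

*ii) Every interval of $(0,1)$ contains uncountably many $\beta$ such that, for $\theta=\beta/2$ and for all $\lambda\neq0$, the operator $H$ has a complete family of eigenfunctions.*

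*iii) If $a_k\ge3$ infinitely often, then for almost every $\beta$ the spectrum of $H$ is purely singular continuous for all $\theta$ and all $\lambda\ne0$.*

**Remark 1.1.** The sequences (1.1) are pattern Sturmian [KZ]. It is conjectured in [DLQ] that every pattern Sturmian potential gives a spectrum of measure zero and purely singular continuous spectral measures. By ii), the second assertion is false, even for uniformly recurrent potentials.

**Remark 1.2.** For the supercritical almost Mathieu operator, approximate reflection symmetries can destroy localization [JS]. Here the approximate symmetries are also what excludes eigenvalues, while an exact symmetry makes them possible. We do not characterize the $\beta$ for which a symmetric phase carries eigenvalues.

## 2. The renormalization equation. Boundedness of the traces

For a potential $V$ and a real $E$, consider the equation
$$\psi(n+1)+\psi(n-1)+V(n)\psi(n)=E\psi(n).\tag{2.1}$$
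We write $\Psi(n)=(\psi(n),\psi(n-1))^T$, and we define the propagator $\Gamma(z)\in Sl_2(\mathbb R)$, $z\in\mathbb Z$, by $\Psi(z)=\Gamma(z)\Psi(0)$. The *sites between $w$ and $z$* are the integers $n$ with $\min(w,z)\le n<\max(w,z)$. Thus $\Gamma(z)$ depends only on the potential between $0$ and $z$.

We set $\delta_k=(-1)^k(q_k\alpha-p_k)>0$. We use two classical facts. First,
$$\|j\alpha\|\ge\delta_k\quad\text{for }0<|j|<q_{k+1}.\tag{2.2}$$
Second, the pairs $(j,j\alpha-p)$ with $j,p\in\mathbb Z$ are exactly the pairs
$$\big(Aq_k+Bq_{k+1},\ (-1)^k(A\delta_k-B\delta_{k+1})\big),\qquad A,B\in\mathbb Z.\tag{2.3}$$

### 2.1 Arcs with endpoints on the orbit

We call an arc $I$ *pinned* if it is open or closed and its endpoints are two distinct points $s\alpha$ (on the left) and $t\alpha$ (on the right), with $s,t\in\mathbb Z$. We denote by $H_I$, $H^+$, $H^-$ the operators with potentials
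$$V_I(n)=\lambda\chi_I(n\alpha),\qquad V^+(n)=\lambda\chi_{[s\alpha,t\alpha)}(n\alpha),\qquad V^-(n)=\lambda\chi_{(s\alpha,t\alpha]}(n\alpha).$$
The sequences $V^\pm$ generate the same minimal and uniquely ergodic subshift $\Omega$. All the operators with potential in $\Omega$ have the same spectrum $\Sigma_I$, which is also their essential spectrum.

The potential $V_I$ is invariant under $n\mapsto s+t-n$, and it differs from each of $V^\pm$ at one site. Hence $H_I$ has essential spectrum $\Sigma_I$, and at most one eigenvalue in each component of $\mathbb R\setminus\Sigma_I$.

N.B.: Since $I$ is not half-open, $H_I$ does not belong to the family (1.1).

In the rest of this section $V=V_I$. After a translation we may assume that $\{s,t\}=\{-R,-1\}$ with $R\ge2$. We set $\Gamma_k=\Gamma(q_k)$. We denote by $F^\pm$ the propagator of $V^\pm$ from $-R$ to $0$, and we set $K=F^+(F^-)^{-1}$.

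**Proposition 2.1.** *There is $k_0$ such that for $k\ge k_0$*
$$V(n+q_k)=V(n)\quad\text{for }0\le n<q_{k+1}-R,\tag{2.4}$$
$$\Gamma_{k+1}=\Gamma_{k-1}\Gamma_k^{a_{k+1}},\qquad \Gamma_k\Gamma_{k-1}\Gamma_k^{-1}\Gamma_{k-1}^{-1}=K^{(-1)^k}.\tag{2.5}$$

Proof: If $n\geq0$ and $V(n+q_k)\ne V(n)$, then an endpoint $u\alpha$ of $I$ lies strictly between $n\alpha$ and $(n+q_k)\alpha$. By (2.2) we have $n-u\ge q_{k+1}$. This proves (2.4).

Let $w_k$ be the word $V(0)\cdots V(q_k-1)$. For large $k$, (2.4) gives $w_{k+1}=w_k^{a_{k+1}}w_{k-1}$, which is the first relation in (2.5). It also shows that $w_kw_{k-1}$ is a prefix of $V(0)V(1)\cdots$, and that $w_{k-1}w_k$ agrees with this prefix except in its last $R$ letters.

For each fixed $n$ and large $k$, $V(n+q_k)$ equals $V^+(n)$ if $k$ is even and $V^-(n)$ if $k$ is odd. So the last $R$ letters of $w_k$ have propagator $F^+$ or $F^-$, according to the parity of $k$. Hence $\Gamma_k\Gamma_{k-1}(\Gamma_{k-1}\Gamma_k)^{-1}=K^{(-1)^k}$. $\diamondsuit$

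### 2.2 The orbit of an energy of the spectrum

The next lemma is the classical trace map bound ([Sü], [BIST], [DL]). We include a proof.

**Lemma 2.1.** *If $E\in\Sigma_I$, the traces of $\Gamma_k$ and of $\Gamma_{k-1}\Gamma_k$ are bounded in $k$.*

Proof: Set $x_k=\operatorname{tr}\Gamma_k$ and $y_{k,i}=\operatorname{tr}(\Gamma_{k-1}\Gamma_k^i)$. For $k\ge k_0$, writing $a=a_{k+1}$, we have
$$y_{k,i+1}+y_{k,i-1}=x_ky_{k,i},\qquad y_{k,0}=x_{k-1},\qquad y_{k,a}=x_{k+1},\qquad y_{k,a\pm1}=y_{k+1,\pm1}.$$
When $|x_k|>2$, an inequality $|y_{k,i+1}|\ge\frac12|x_ky_{k,i}|$ propagates to all larger $i$. The same holds for the strict inequality, and with the direction of $i$ reversed.

Suppose that $|x_{k-1}|>2$ and $|x_k|>2$. If $|y_{k,1}|>\frac12|x_kx_{k-1}|$, then these three strict inequalities pass from $k$ to $k+1$. They also hold at nearby energies. So a neighbourhood of $E$ avoids the spectra of all the periodic operators with period $w_j$, $j\ge k$. For even $j$ these operators converge strongly to $H^+$, which contradicts $E\in\Sigma_I$.

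Therefore $|y_{k,-1}|\ge\frac12|x_kx_{k-1}|$. For $k>k_0$, propagating backwards gives $|x_{k-2}|\ge|x_k|$ and the same situation at level $k-1$. By induction, $|x_k|$ and $|x_{k-1}|$ are at most $\max(|x_{k_0}|,|x_{k_0-1}|)$.

There remains the case where $|x_k|>2$ and $|x_{k-1}|,|x_{k+1}|\le2$. Then $|y_{k,i}|$ is convex in $i$, so $|y_{k,1}|\le2$. The Fricke identity
$$x_k^2+x_{k-1}^2+y_{k,1}^2-x_kx_{k-1}y_{k,1}=\operatorname{tr}K+2$$
now bounds $x_k$. Thus $(x_k)$ is bounded, and by the same identity so is $(y_{k,1})$. $\diamondsuit$

## 3. Spectral analysis at a symmetric phase

We first treat the pinned arcs. Theorem 1.1 ii) is then obtained as a limit.

**Theorem 3.1** (The pure point case). *For every pinned arc $I$ and every $\lambda\ne0$, the eigenfunctions of $H_I$ with eigenvalues outside $\Sigma_I$ form a complete family.*

Proof: We keep the normalization of Section 2.1. The restriction of $H_I$ to the functions that are even, or odd, with respect to $(s+t)/2$ is a half-line Jacobi matrix. Let $\mu$ be its spectral measure. We have to show that $\mu(\Sigma_I)=0$.

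Let $\psi_E$ be the solution of (2.1) with the chosen parity, normalized so that the $\psi_E(n)$, $n\ge-1$, are orthonormal polynomials in $L^2(\mu)$. By Proposition 1.1, $\mu$ is singular. By [KP], for $\mu$-almost every $E$ the solution $\psi_E$ is therefore subordinate. This means that
$$\|\Psi_E\|_N/\|\Phi\|_N\to0\quad\text{as }N\to\infty\tag{3.1}$$
for every solution $\phi$ independent of $\psi_E$, where $\|\Phi\|_N^2=\sum_{n=0}^{N}\|\Phi(n)\|^2$.

Let $\phi_E$ be the solution with $\Phi_E(0)=K\Psi_E(0)$. We claim that it is independent of $\psi_E$ for all but finitely many $E$. Up to sign, their Wronskian is
$$\det\big((F^+)^{-1}\Psi_E(0),\,(F^-)^{-1}\Psi_E(0)\big).$$
The potentials $V^\pm$ are obtained from $V_I$ by adding the same number $\lambda'=\pm\lambda$, one at the site $-1$ and the other at the site $-R$. Let $g_u$ be the solution with $g_u(u)=0$ and $g_u(u-1)=1$. To the left of $u$, a change at the site $u$ replaces $\psi_E$ by $\psi_E-\lambda'\psi_E(u)g_u$. So the determinant equals, up to sign,
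$$\lambda'\big(\psi_E(-R)^2-\psi_E(-1)^2\big)+\lambda^2\psi_E(-1)\psi_E(-R)g_{-R}(-1).$$
By parity this is $\pm\lambda^2\psi_E(-1)^2g_{-R}(-1)$, a non-zero polynomial in $E$. This proves the claim.

Take $E\in\Sigma_I$ and $k$ large and even. By (2.5) and the Cayley–Hamilton theorem,
$$K=c_0+c_1\Gamma_k+c_2\Gamma_{k-1}+c_3\Gamma_{k-1}\Gamma_k,$$
where the $c_i$ are universal polynomials in $x_k,x_{k-1},y_{k,1}$. They are bounded by Lemma 2.1.

By (2.4), the potential between $0$ and $N=q_k-R$ is unchanged by the translations by $q_k$, $q_{k-1}$ and $q_k+q_{k-1}$. Hence for $0\le n\le N$
$$\Phi_E(n)=c_0\Psi_E(n)+c_1\Psi_E(n+q_k)+c_2\Psi_E(n+q_{k-1})+c_3\Psi_E(n+q_k+q_{k-1}),$$
and thus
$$\|\Phi_E\|_N\le C(E)\,\|\Psi_E\|_{3q_k}.\tag{3.2}$$

We now argue as in [LS]. Since $\int\|\Psi_E\|^2_{3q_k}d\mu=O(q_k)$, Fatou's lemma and (3.2) show that, for $\mu$-almost every $E\in\Sigma_I$, we have $\|\Phi_E\|_N^2=O(N)$ along a subsequence. If the Wronskian $W$ of $\psi_E$ and $\phi_E$ is not zero, then $\|\Psi_E\|_N\|\Phi_E\|_N\ge|W|N$. Along this subsequence the ratio in (3.1) is then bounded below. So the restriction of $\mu$ to $\Sigma_I$ is carried by a finite set.

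Finally, (2.4) gives $\Psi_E(2q_k)-x_k\Psi_E(q_k)+\Psi_E(0)=0$ for large $k$. For $E\in\Sigma_I$ the $x_k$ are bounded, so $\psi_E\notin\ell^2$. Hence $\mu$ has no atom in $\Sigma_I$. $\diamondsuit$

We now move the endpoints of the arc. For $k$ large, we define the pinned arc $I^{(k)}$ by
$$I^{(k)}=(s\alpha-\delta_k,\ t\alpha+\delta_k)\ \text{ if $I$ is closed},\qquad I^{(k)}=[s\alpha+\delta_k,\ t\alpha-\delta_k]\ \text{ if $I$ is open}.$$
We denote by $\mathcal E(I,\epsilon)$ the set of pairs $(\lambda,\psi)$ such that $\epsilon\le|\lambda|\le1/\epsilon$ and $\psi$ is a normalized eigenfunction of $H_I$ whose eigenvalue is at distance at least $\epsilon$ from $\Sigma_I$.

**Lemma 3.1.** *Let $I$ be pinned and let $\epsilon,\eta>0$. For infinitely many $k$ there is $\epsilon'>0$ with the following property. For every $(\lambda,\psi)\in\mathcal E(I,\epsilon)$ there is $(\lambda,\psi')\in\mathcal E(I^{(k)},\epsilon')$ with $\|\psi-\psi'\|\le\eta$.*

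**Remark 3.1.** The operator $H_I$ is $H^+$ with one defect, and the new arc creates infinitely many copies of this defect. All the copies come in pairs, whose levels are split as in a dimerized chain [SSH]. The original defect stays alone, so it is not resonant with them.

Proof: Passing to the complementary arc changes the sign of $\lambda$ and shifts the energy, so we may assume that $I$ is closed. We write $q,q',\delta,\delta'$ for $q_k,q_{k+1},\delta_k,\delta_{k+1}$. One of two cases occurs.

* (A) We have $q'\ge\frac73q$ for infinitely many $k$. We then consider only these $k$.
* (B) We have $a_k=1$ for all large $k$. Then $\delta'/\delta=g$ for large $k$ and $q'/q\to1+g$, where $g=(\sqrt5-1)/2=0.618\ldots$

Indeed, (A) holds if $a_k\ge3$ infinitely often. If $a_k\le2$ for all large $k$, then $q_{k-1}\ge q_k/3$, and (A) holds as soon as $a_k=2$ infinitely often.

Let $(\lambda,\psi)\in\mathcal E(I,\epsilon)$, with eigenvalue $E$. All the estimates below are uniform on $\mathcal E(I,\epsilon)$.

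*The Green function.* By Johnson's theorem [J], the transfer matrix cocycle over $\Omega$ is uniformly hyperbolic for $E\notin\Sigma_I$. Its stable and unstable directions are transverse and jointly continuous in $(\omega,\lambda,E)$, and $(\lambda,E)$ stays in a compact set. By unique ergodicity, the mean rates of contraction and expansion along these directions converge uniformly to the Lyapunov exponent $L=L(\lambda,E)$. This exponent is bounded above and away from $0$.

For $m\le n$, the Green function of $\omega\in\Omega$ is $G_\omega(m,n)=\phi^-(m)\phi^+(n)/W$, where $\phi^\pm$ decays at $\pm\infty$. Here $|W|$ is comparable to $\|\Phi^-(j)\|\|\Phi^+(j)\|$ for every $j$. Hence
$$|G_\omega(m,n)|\le e^{-(L+o(1))|n-m|}\quad\text{as }|n-m|\to\infty.\tag{3.3}$$
If $|G_\omega(m,m)|$ and $|G_\omega(n,n)|$ are bounded below, then $|\phi^-(m)|$ and $|\phi^+(n)|$ are comparable to $\|\Phi^-(m)\|$ and $\|\Phi^+(n)\|$. In that case (3.3) is an equality.

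We set $\tau=e^{-Lq}$ and $G^\pm=(H^\pm-E)^{-1}$. Let $\Pi_n$ be the projection on the site $n$. Since $H_I=H^++\lambda\Pi_t=H^-+\lambda\Pi_s$, we have
$$\psi=-\lambda\psi(t)G^+(\cdot,t),\qquad G^+(t,t)=G^-(s,s)=-1/\lambda.\tag{3.4}$$

*The defects.* Let $D=\{n\ne0:\|n\alpha\|<\delta\}$. For $n\in D$, set $\hat n=n+t$ if $n\alpha\in(0,\delta)$, and $\hat n=n+s$ if $n\alpha\in(-\delta,0)$. Then
$$H_{I^{(k)}}=\tilde H+\lambda\Pi_t,\qquad\text{where }\tilde H=H^++\lambda\sum_{n\in D}\Pi_{\hat n}.$$
By (2.3), $D$ is the union of the pairs $\{n_B,n_B+q\}$, $B\ne0$, where $n_B=Bq'+\lfloor B\delta'/\delta\rfloor q$. Every $n\in D$ satisfies $|n|\ge q'$. On each side of $0$, the gap between consecutive pairs is $q'-q$ or $q'$.

In case (A) we call *clusters* these pairs. They are at distance at least $\frac43q$ from each other.

In case (B) two consecutive gaps cannot both equal $q'-q$, because $2g>1$. We join the pairs separated by a gap $q'-q$. The clusters are then pairs, or quadruples with spacings $q,\ q'-q,\ q$. They are at distance at least $q'$ from each other.

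*Inversion of $\tilde H-E$.* Consider on $\ell^2(D)$ the matrix
$$M(m,n)=\lambda^{-1}\mathbf 1_{m=n}+G^+(\hat m,\hat n).$$
For $n\in D$, the translate $V^+(n+\cdot)$ agrees with $V^+$ or with $V^-$, according to the sign of $n\alpha$, at all sites at distance less than $q'$ from both $s$ and $t$. This follows from (2.2). The resolvent identity, with (3.3) and (3.4), gives $|M(n,n)|\le\tau^3$ for large $k$. In particular (3.3) is an equality for the off-diagonal entries of $M$.

Write $M=M_0+M_1$, where $M_0$ retains the off-diagonal entries within each cluster. The block of a pair has an inverse of norm $\tau^{-1+o(1)}$. In case (A), the Schur test gives $\|M_1\|\le\tau^{4/3+o(1)}$.

In case (B), it gives $\|M_1\|\le\tau^{1+g+o(1)}$. Consider the block of a quadruple, indexed by $1,2,3,4$.

* In its determinant, the permutation $(12)(34)$ contributes $\tau^{4+o(1)}$. Every other permutation without fixed point crosses the middle spacing at least twice, and contributes at most $\tau^{4+2g+o(1)}$.
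* A term of a cofactor is a product of three entries. It uses a row and a column with index in $\{1,4\}$. So either it contains the entry $(1,4)$ or $(4,1)$, or two of its entries are at most $\tau^{1+o(1)}$ and the third is at most $\tau^{g+o(1)}$. In both cases it is at most $\tau^{2+g+o(1)}$.

The inverse of the block therefore has norm at most $\tau^{-(2-g)+o(1)}$, and $2-g<1.39<1+g$.

In both cases $\|M_0^{-1}\|\|M_1\|\to0$, and $\|M^{-1}\|\le\tau^{-1.39}$ for large $k$. Let $\iota$ be the isometric embedding of $\ell^2(D)$ in $\ell^2(\mathbb Z)$ given by $n\mapsto\hat n$. Then $\tilde H-E$ has the inverse $G^+-G^+\iota M^{-1}\iota^*G^+$, and for large $k$
$$\operatorname{dist}(E,\sigma(\tilde H))\ge r:=\tau^{1.4}.$$

*Conclusion.* Since $H_{I^{(k)}}$ is a rank one perturbation of $\tilde H$, its spectral projection on $(E-r,E+r)$ has rank at most one. On the other hand, by (3.3) and (3.4),
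$$\|(H_{I^{(k)}}-E)\psi\|=|\lambda|\Big(\sum_{n\in D}|\psi(\hat n)|^2\Big)^{1/2}\le\tau^{1.6}.$$
So this projection has rank one, and $\psi$ is within $\tau^{0.2}$ of its range. The corresponding eigenvalue is within $\tau^{1.6}$ of $E$. It is therefore at distance at least $r/2$ from $\sigma(\tilde H)$, which contains $\Sigma_{I^{(k)}}$. For fixed $k$, the number $r$ is bounded below on $\mathcal E(I,\epsilon)$. $\diamondsuit$

*Proof of Theorem 1.1 ii).* Start from a closed arc $I_1=[-h_1,h_1]$ with $h_1=\|t\alpha\|$, $t\neq0$. These values of $h_1$ are dense in $(0,\frac12)$. We construct arcs $I_{j+1}=I_j^{(k_j)}$, centred at $0$ and of half-length $h_{j+1}$, together with decreasing numbers $\epsilon_j\le1/j$.

Suppose that $I_j$ is given. Let $P_j$ be the spectral projection of $H_{I_j}$ on the energies at distance at least $\epsilon_j$ from $\Sigma_{I_j}$. We take $\epsilon_j$ smaller than the $\epsilon'$ of the previous step, and so small that
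$$\|(1-P_j)\mathbf 1_n\|<1/j\qquad\text{for }|n|\le j\text{ and }1/j\le|\lambda|\le j.\tag{3.5}$$
For a single $\lambda$ this is possible by Theorem 3.1. The operator is norm continuous in $\lambda$, and $\Sigma_{I_j}$ is continuous in $\lambda$ for the Hausdorff distance. So a smaller $\epsilon_j$ works on a neighbourhood of that $\lambda$, and compactness gives (3.5).

There is at most one eigenvalue in each gap, so the rank of $P_j$ is at most some $N_j$ for all these $\lambda$. We take $N_j$ increasing in $j$. We then choose $k_j>k_{j-1}$ by Lemma 3.1, with $\epsilon=\epsilon_j$ and $\eta=2^{-j}/N_j$. We also require $\delta_{k_j}$ to be smaller than the distance from $h_j$ to $\frac12$, and to each of the numbers $\|n\alpha\|\ne h_j$ with $|n|\le j$.

The $h_j$ are the partial sums of an alternating series. Their limit $h$ satisfies $0<|h-h_j|<\delta_{k_j}$. Hence $h\in(0,\frac12)$, and $h\ne\|n\alpha\|$ for all $n$. So $H_{I_j}$ converges strongly to the operator (1.1) with $\beta=2h$ and $\theta=h$.

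Fix $\lambda\ne0$ and $n$, and take $j$ large. Each normalized eigenfunction in the range of $P_j$ starts a convergent sequence of eigenfunctions of $H_{I_j},H_{I_{j+1}},\ldots$ Its limit is an eigenfunction of $H$, at distance at most $2^{1-j}/N_j$ from the initial one. By (3.5), $\mathbf 1_n$ is within $1/j+2^{1-j}$ of the span of the eigenfunctions of $H$. These eigenfunctions are therefore complete.

The number $h$ is as close to $h_1$ as we wish. At each step we may choose between two admissible values $k\ne k'$, and require the next $\delta_{k_{j+1}}$ to be smaller than $\frac12|\delta_k-\delta_{k'}|$. Different sequences of choices then give different limits $h$. $\diamondsuit$

## 4. The continuous spectrum

In this section $V$ is the potential (1.1). With Proposition 1.1, the next lemma gives Theorem 1.1 i).

**Lemma 4.1.** *If $\theta$ is not symmetric, no non-zero solution of (2.1) tends to $0$ at both $+\infty$ and $-\infty$.*

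We first prove three auxiliary lemmas. We set
$$\rho_z=S\,\Gamma(z),\qquad S=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \xi_z=2\theta-\beta+(z-1)\alpha\in\mathbb T.$$
The matrix $\rho_z$ has determinant $-1$. The phase is symmetric if and only if some $\xi_z$ vanishes. Moreover
$$V(z-1-n)=\lambda\chi_{(0,\beta]}(\theta+n\alpha-\xi_z).\tag{4.1}$$

**Lemma 4.2.** *If $V(z-1-n)=V(n)$ for all sites $n$ between $0$ and $w$, then $\rho_w\rho_z=\Gamma(z-w)$. In particular, if this holds for $w=z$, then $\rho_z$ is an involution.*

Proof: Let $\psi$ be any solution, and set $\tilde\psi(n)=\psi(z-1-n)$. Then $\tilde\Psi(n)=S\Psi(z-n)$, and $\tilde\psi$ satisfies (2.1) at the sites between $0$ and $w$. Hence $S\Psi(z-w)=\Gamma(w)S\Psi(z)$. $\diamondsuit$

We call *switch of level $k$* a site $n$ with $-q_k\le n<0$ and $V(n+q_k)\ne V(n)$. The following lemma replaces the renormalization equation (2.5) when the arc is arbitrary.

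**Lemma 4.3.** *Let $k$ be large and even, and write $q,q',\delta,\delta'$ for $q_k,q_{k+1},\delta_k,\delta_{k+1}$. Suppose that there is a switch $n_0$ of level $k$ and a switch $m_0$ of level $k+1$. Set*
$$z_1=n_0+m_0+1,\qquad z_2=z_1+q,\qquad z_3=z_1+q',\qquad z_4=z_1+q+q'.$$
*Then $\|\xi_{z_i}\|\le2\delta$, the four matrices $\rho_{z_i}$ are involutions, and*
$$\rho_{z_2}\rho_{z_1}=\Gamma(-q),\quad\rho_{z_3}\rho_{z_1}=\Gamma(-q'),\quad\rho_{z_3}\rho_{z_4}=\Gamma(q),\quad\rho_{z_2}\rho_{z_4}=\Gamma(q'),\tag{4.2}$$
$$\operatorname{tr}\big(\Gamma(-q)\Gamma(q)\big)=2.\tag{4.3}$$

Proof: We use the following implications, where $j\alpha$ is taken modulo 1:
$$\begin{aligned}
j\alpha\in(0,\delta)&\ \Longrightarrow\ j\notin(-q',\,q+q'),\\
j\alpha\in(0,\delta+\delta')&\ \Longrightarrow\ j\notin(-q',\,q),\\
j\alpha\in(-\delta',\delta)&\ \Longrightarrow\ j\notin(0,\,q+q').
\end{aligned}\tag{4.4}$$
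To check them, use (2.3) and suppose that $A\delta-B\delta'>0$. If $A\le0$, then $B\le-1$. If $A\ge1$, the upper bound $\delta$ forces $B\ge1$, and the upper bound $\delta+\delta'$ forces $B\ge0$. This gives the first two lines. The third is the second applied to $j-q'$.

Since $n_0$ and $m_0$ are switches, there are $\gamma,\gamma'\in\{0,\beta\}$ with
$$\theta+n_0\alpha=\gamma-u,\quad0<u\le\delta,\qquad\qquad\theta+m_0\alpha=\gamma'+v,\quad0\le v<\delta'.$$
If $\gamma=\gamma'$, then $(m_0-n_0)\alpha=u+v$ with $-q'<m_0-n_0<q$, contrary to (4.4). So $\gamma+\gamma'=\beta$.

The same argument shows that every switch of level $k$ is attached to the endpoint $\gamma$. By (2.2), $n_0$ is then the only one. The products $\Gamma(-q)^{-1}$ and $\Gamma(q)$ thus differ in a single one-step factor, so $\Gamma(-q)\Gamma(q)$ is unipotent. This proves (4.3).

The four numbers $\xi_{z_i}$ are
$$v-u,\qquad v-u+\delta,\qquad v-u-\delta',\qquad v-u+\delta-\delta',$$
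which gives the bound on them.

What remains involves finitely many sites, and a small increase of $\theta$ does not change the potential there. We may therefore assume that $0<u<\delta$, that $0<v<\delta'$, and that none of these sites falls on $0$ or $\beta$.

Let $z=z_i$ and $n^*=z-1-n$, and suppose that $V(n)\ne V(n^*)$. By (4.1), $\theta+n\alpha-\gamma$ or $\theta+n\alpha-\gamma'$ lies between $0$ and $\xi_z$. In the second case, so does $\theta+n^*\alpha-\gamma=\xi_z-(\theta+n\alpha-\gamma')$. Hence $(n-n_0)\alpha$ or $(n^*-n_0)\alpha$ lies between $u$ and $u+\xi_z$.

This last interval is contained in $(0,\delta)$ for $i=1,4$, in $(0,\delta+\delta')$ for $i=2$, and in $(-\delta',\delta)$ for $i=3$. By (4.4), we have $V(n)=V(n^*)$ whenever $n$ and $n^*$ are both sites between

* $n_0-q'+1$ and $n_0+q+q'$, for $i=1,4$;
* $n_0-q'+1$ and $n_0+q$, for $i=2$;
* $n_0+1$ and $n_0+q+q'$, for $i=3$.

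Recall that $-q\le n_0\le-1$ and $-q'\le m_0\le-1$. So the first closed interval contains $0,\pm q,\pm q'$ and all the $z_i$. The second contains $0$ and $z_2$, and the third contains $0$ and $z_3$.

The map $n\mapsto n^*$ sends the sites between $0$ and $w$ to the sites between $z-w$ and $z$. Lemma 4.2 therefore applies with $w=z=z_i$, and also with $w\in\{z_2,z_3\}$ and $z\in\{z_1,z_4\}$. $\diamondsuit$

**Lemma 4.4.** *Let $\rho,\rho'$ be two sequences of real $2\times2$ involutions of determinant $-1$, with upper right entries $b,b'$. Suppose that the first columns of $\rho$, $\rho'$ and $\rho'\rho$ tend to $0$. Then $b'/b\to0$ and*
$$\rho'\rho=\begin{pmatrix}o(1)&o(b)\\ o(1/b')&(1+o(1))\,b/b'\end{pmatrix}.$$

Proof: We have $\rho=\begin{pmatrix}d&b\\c&-d\end{pmatrix}$ with $d\to0$ and $bc=1-d^2\to1$, and likewise for $\rho'$. Then
$$\rho'\rho=\begin{pmatrix}d'd+b'c&d'b-b'd\\c'd-d'c&c'b+d'd\end{pmatrix}.$$
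The upper left entry tends to $0$, so $b'/b\to0$. The other three estimates follow. $\diamondsuit$

*Proof of Lemma 4.1.* Suppose that a real solution $\psi\ne0$ tends to $0$ at both ends. We write all matrices in an orthonormal basis whose first vector is parallel to $\Psi(0)$. The first columns of $\Gamma(z)$ and $\rho_z$ then tend to $0$ as $|z|\to\infty$. There are two cases.

*First case: for infinitely many $k$ there is no switch of level $k$.* Take such a $k$, and write $p/q=p_k/q_k$. Between $-q$ and $q$, the potential coincides with a $q$-periodic sequence.

The points $n\alpha$, $0\le n<q$, have the same cyclic order as the points $np/q$. So the residues $np$ of the sites where this periodic sequence equals $\lambda$ form an interval of $\mathbb Z/q\mathbb Z$. The sequence is therefore invariant under $n\mapsto z-1-n$ for all $z$ in some class modulo $q$. Choose $z_1\in[-q,0)$ in this class, and set $z_2=z_1+q$.

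By Lemma 4.2, $\rho_{z_1}$ and $\rho_{z_2}$ are involutions, and
$$\rho_{z_2}\rho_{z_1}=\Gamma(-q),\qquad\rho_{z_1}\rho_{z_2}=\Gamma(q).$$
If $z_1$ or $z_2$ took the same value $z$ infinitely often, we would have $V(z-1-n)=V(n)$ for all $n$. By (4.1) and the density of the orbit, this would give $\xi_z=0$. Hence $|z_1|,|z_2|\to\infty$.

Let $b_i$ be the upper right entry of $\rho_{z_i}$. Lemma 4.4 gives both $b_2/b_1\to0$ and $b_1/b_2\to0$, which is impossible.

*Second case: there is a switch of every large level.* We apply Lemma 4.3 with $k\to\infty$. Since $\xi_{z_i}\to0$ and no $\xi_z$ vanishes, we have $|z_i|\to\infty$. By (4.2) and Lemma 4.4,
$$b_j/b_i\to0\qquad\text{for }j\in\{2,3\}\text{ and }i\in\{1,4\}.$$
Lemma 4.4, applied to $\Gamma(-q)=\rho_{z_2}\rho_{z_1}$ and $\Gamma(q)=\rho_{z_3}\rho_{z_4}$, also gives
$$\operatorname{tr}\big(\Gamma(-q)\Gamma(q)\big)=o(1)+o\Big(\frac{b_1}{b_3}\Big)+o\Big(\frac{b_4}{b_2}\Big)+(1+o(1))\,\frac{b_1}{b_3}\,\frac{b_4}{b_2}.$$
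Both $|b_1/b_3|$ and $|b_4/b_2|$ tend to infinity, so the trace is unbounded. This contradicts (4.3). $\diamondsuit$

*Proof of Theorem 1.1 iii).* Only the symmetric phases remain. Up to a translation, they give the potentials $\lambda\chi_{[-\beta/2,\beta/2)}(c+n\alpha)$ with $c\in\{0,\frac12,\frac\alpha2,\frac{1+\alpha}2\}$. We fix $c$. We have
$$\frac1{q_k\delta_k}=a_{k+1}+\frac{q_{k-1}}{q_k}+\frac{\delta_{k+1}}{\delta_k}\ge\frac72$$
for infinitely many $k$. Indeed, either $a_{k+1}\geq4$ infinitely often, or both fractions are eventually at least $\frac14$. We consider only these $k$.

Let $A_n$ be the closed arc of length $\delta_k$ joining $c+n\alpha$ and $c+(n+q_k)\alpha$, and let $B_k$ be the union of the $A_n$ for $-2q_k\le n<q_k$. Note that $-A_n$ equals $A_{-n-q_k}$ or $A_{-n-q_k-1}$, depending on $c$.

If $\beta/2\notin B_k$, then $V(n+q_k)=V(n)$ for $-q_k\le n<q_k$. When this holds for infinitely many $k$, Gordon's lemma [G] excludes eigenvalues for every $\lambda$.

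By equidistribution, $\limsup_k|B_k\cap U|\le\frac67|U|$ for every arc $U$. By the Lebesgue density theorem, the set of points that belong to all but finitely many $B_k$ has measure zero. $\diamondsuit$
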